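\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Retr}{\operatorname{Re\,tr}}

\title[Symmetric spaces in subquadratic dimension]
{Local isometric embeddings of Riemannian symmetric spaces in subquadratic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Janet--Cartan theorem realizes every analytic Riemannian $m$-manifold locally in the Euclidean space of dimension $m(m+1)/2$. For the complex and quaternionic projective and hyperbolic spaces, the known local isometric embeddings also need a dimension of order $m^2$. We prove that every $m$-dimensional Riemannian symmetric space can be locally isometrically embedded in dimension $O(m^{1.85})$. The exponent is $11/6$ in rank one, and $1.19$ when no factor is a Grassmann manifold or the dual of one. In particular, the canonical embeddings of $P^n(\C)$ and $P^n(\HH)$ exceed the least local embedding dimension by a power of $n$. The main tool is an identity between quadrilinear forms, which we prove by the symbolic method. As applications, we embed some Lie groups with left-invariant metrics, and we bound the least dimension for $P^n(\C)$ from below by the length of a Hurwitz composition formula.
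\end{abstract}

\maketitle

\section{Introduction}

Given a Riemannian manifold $(M^m,g)$, an \textit{isometric embedding} into $\R^N$ is an embedding $F=(F_1,\dots,F_N)$ which solves the differential equation
$$
dF_1{}^2+\cdots+dF_N{}^2=g.
$$
When $g$ is real analytic, local solutions exist for $N=m(m+1)/2$ by the theorem of Janet \cite{J} and Cartan \cite{Car}, and for a generic metric this number cannot be lowered. (For recent progress on smooth metrics, see \cite{L} and the references there.) Special metrics may need much less. Agaoka and Hashinaga \cite{AH2} characterized, under a genericity assumption, the $3$-dimensional metrics realized in $\R^4$, and they applied the result to the question of the least dimension for left-invariant metrics on Lie groups (see also \cite{AH1}). The same question can be asked for any locally homogeneous space $M$. We denote by $\nu(M)$ the least $N$ such that a non-empty open subset of $M$ has a smooth isometric embedding into $\R^N$.

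This number has been studied most closely for symmetric spaces. Kobayashi \cite{Ko} constructed equivariant isometric embeddings of a large class of compact symmetric spaces, now called the \textit{canonical embeddings}. Agaoka and Kaneda proved that they attain $\nu(M)$ for $Sp(n)$, for $Sp(n)/U(n)$, and for the quaternionic and Cayley projective planes (\cite{AK1}, \cite{AK3}). In these cases $\nu(M)$ is close to $2m$.

For other basic spaces, even the order of magnitude is unknown. The lower bounds of \cite{AK2} and the canonical embeddings give
\begin{equation}\label{gap}
\begin{aligned}
4n-2 &\leq \nu(P^n(\C)) \leq n^2+2n,\\
8n-3 &\leq \nu(P^n(\HH)) \leq 2n^2+3n.
\end{aligned}
\end{equation}
As far as we know, these upper bounds have never been improved. A symmetric space of non-compact type has no equivariant embedding at all. Apart from the real hyperbolic spaces, for which $\nu=2m-1$, we know of no subquadratic bound in the literature for any series of irreducible spaces of this type.

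In this paper we show that no family of symmetric spaces needs a quadratic dimension. Two conventions are in force throughout. All constructions take place near one point, and the neighborhood is shrunk without further notice. The letter $C$ denotes a positive absolute constant, whose value may change from line to line.

Our main result is the following.

\begin{thm}\label{MainTh}
Let $(M^m,g)$ be a Riemannian locally symmetric space. Then each point of $M$ has a neighborhood which admits a real analytic isometric embedding into $\R^N$ with
$$
N\leq C\,m^{1.85}.
$$
Moreover:

$(1)$ If $M$ has rank one, we can take $N\leq C\,m^{11/6}$.

$(2)$ If no irreducible local factor of $M$ is a real, complex or quaternionic Grassmann manifold or the non-compact dual of one, we can take $N\leq C\,m^{1.19}$.
\end{thm}

\begin{cor}\label{MainCor}
The numbers $\nu(P^n(\C))$ and $\nu(P^n(\HH))$ are $O(n^{11/6})$. In particular, for all sufficiently large $n$, the canonical embeddings of these spaces are not least dimensional among local isometric embeddings.
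\end{cor}

Thus the minimality theorem of \cite{AK1} for $P^2(\HH)$ does not extend to all $P^n(\HH)$.

The proof has three steps.

\medskip

\noindent
(A) Suppose that $g$ is a sum of products $du\,dv$, with arbitrary signs, and that the functions $u,v$ are obtained from the coordinates by linear operations and $s$ substitutions into functions of one variable. We show that $g$ is then locally realized in $\R^{m+2s}$ (Proposition~\ref{Prop_chain}).

\medskip

\noindent
(B) The Fubini--Study metric contains the square of a non-closed $1$-form with $O(n)$ terms. Expanding this square gives $O(n^2)$ terms. We show that $O(n^{11/6})$ substitutions are nevertheless enough (Proposition~\ref{Prop_product}). This is the central step, and it rests on an identity between four homogeneous polynomials.

\medskip

\noindent
(C) We write the metric of each classical symmetric space in a form to which (A) and (B) apply. Fast matrix multiplication is used here.

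\medskip

Step (B) owes its idea to the subquadratic sum-of-squares formulas of Hrube\v{s} \cite{Hr}. He combines products of Clifford generators with a polynomial of low degree in the number of their common indices. We use a similar polynomial with commuting variables in place of Clifford generators. A sum-of-squares formula alone would not suffice for our argument, because we must also control tensor ranks, for all three ways of pairing four vectors.

There is a relation in the opposite direction as well. Every local isometric embedding of $P^n(\C)$ in codimension $r$ produces a sum-of-squares formula with $4r$ terms (Theorem~\ref{Appl2}). Hence an embedding in dimension $n^{1+o(1)}$ would determine the growth exponent in Hurwitz's problem over $\C$. As a further application, we embed the $m$-dimensional Heisenberg group in dimension $O(m^{11/6})$, and a class of solvable groups in dimension $15m$ (Theorem~\ref{Appl1}).

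We do not determine the exact order of $\nu(P^n(\C))$. Our embeddings are local, and the constant $C$ is large, so that (\ref{gap}) is not improved for small $n$.

\medskip

The paper is arranged as follows. In \S 2 we collect the known results which we use. Steps (A), (B) and (C) are carried out in \S 3, \S 4 and \S 5, respectively. The applications are given in \S 6. For a survey of local isometric embeddings of symmetric spaces, we refer to \cite{AK3}.

\section{Basic facts and known results on symmetric spaces and bilinear maps}

We regard symmetric $2$-tensors as quadratic forms. Thus the product $\theta\eta$ of two $1$-forms is $X\mapsto\theta(X)\eta(X)$, and likewise for matrices of $1$-forms. The letter $\K$ stands for $\R$, $\C$ or $\HH$.

\begin{thm}[\cite{J}, \cite{Car}]\label{JC}
Each point of a real analytic Riemannian $m$-manifold has a neighborhood which admits a real analytic isometric embedding into $\R^{m(m+1)/2}$.
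\end{thm}

We also need Cartan's classification (see \cite{He}, Chapters V, VIII and X).

\begin{thm}\label{Class}
A Riemannian locally symmetric space is real analytic, and is locally a product of a Euclidean space and irreducible symmetric spaces. Up to scaling and local isometry, and with finitely many exceptions, an irreducible factor is the space of non-compact type associated with one of the following simple Lie algebras, or its compact dual:

\smallskip

$({\rm I})$ \ $\mathfrak{sl}(n,\K)$, $\mathfrak{so}(n,\C)$, $\mathfrak{so}^*(2n)$, $\mathfrak{sp}(n,\R)$, $\mathfrak{sp}(n,\C)$.

\smallskip

$({\rm II})$ $\mathfrak{so}(p,q)$, $\mathfrak{su}(p,q)$, $\mathfrak{sp}(p,q)$, where $1\leq p\leq q$.
\end{thm}

\noindent
The spaces in (II) are the Grassmann manifolds of $p$-planes in $\K^{p+q}$ and their duals. Their dimension is $pq\dim_{\R}\K$.

A real bilinear map $B$ has \textit{rank} at most $r$ if
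$$
B(u,v)=\sum_{p=1}^r\lambda_p(u)\mu_p(v)\,b_p
$$
for some linear forms $\lambda_p,\mu_p$ and constant vectors $b_p$ (cf.\ \cite{BCS}).

\begin{thm}[Coppersmith--Winograd \cite{CW}]\label{CW}
The multiplication of real $(n,n)$-matrices has rank at most $C\,n^{2.38}$.
\end{thm}

Let $V_j$ be the space of real homogeneous polynomials of degree $j$ in $z=(z_1,\dots,z_k)$, and put
$$
D_j=\dim V_j=\binom{k+j-1}{j}.
$$
On the polynomial ring we use the inner product $\langle z^\alpha,z^\beta\rangle=\alpha!\,\delta_{\alpha\beta}$. If $u(\partial)$ denotes the differential operator obtained from $u$ by replacing $z_i$ with $\partial/\partial z_i$, then
\begin{equation}\label{adj}
\langle uv,y\rangle=\langle v,u(\partial)y\rangle .
\end{equation}
The next lemma is the standard method of multiplying polynomials by interpolation.

\begin{lem}\label{Lem_poly}
For $0\leq j\leq d$, the bilinear maps
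\begin{align*}
V_j\times V_{d-j}&\longrightarrow V_d, & (u,v)&\mapsto uv,\\
V_j\times V_d&\longrightarrow V_{d-j}, & (u,y)&\mapsto u(\partial)y
\end{align*}
have rank at most $D_d$.
\end{lem}

\begin{proof}
Choose $D_d$ points $\zeta_p\in\R^k$ such that the evaluations at these points form a basis of $V_d^*$. Let $\{L_p\}$ be the dual basis of $V_d$. Then $uv=\sum_p u(\zeta_p)v(\zeta_p)L_p$, which proves the first assertion. Define $b_p\in V_{d-j}$ by $\langle v,b_p\rangle=v(\zeta_p)$. From (\ref{adj}) we get $u(\partial)y=\sum_p u(\zeta_p)\langle L_p,y\rangle\, b_p$.
\end{proof}

\section{A criterion for local isometric embeddability}

\subsection{Chains}
Fix analytic coordinates $f_1,\dots,f_m$ near a point $o\in M$. A \textit{chain with $s$ steps} is a sequence of functions $f_1,\dots,f_{m+s}$ near $o$ such that
$$
f_a=\psi_a(\ell_a)\qquad(m<a\leq m+s).
$$
Here $\ell_a$ is a linear combination of $1,f_1,\dots,f_{a-1}$ with constant coefficients, and $\psi_a$ is an analytic function of one variable defined near $\ell_a(o)$.

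We call a function \textit{available} if it is a linear combination of $1,f_1,\dots,f_{m+s}$ with constant coefficients. A map with values in a real vector space is available if its components are. A symmetric $2$-tensor is \textit{available} if it is a finite sum of products $du\,dv$ with available $u$ and $v$. The number of terms in this sum plays no role. Whatever is available remains so when steps are added to the chain.

\begin{prop}\label{Prop_chain}
Suppose that a Riemannian metric $g$ is available for a chain with $s$ steps. Then a neighborhood of $o$ admits a real analytic isometric embedding into $\R^{m+2s}$.
\end{prop}

\begin{proof}
We first normalize the chain. Subtract $f_i(o)$ from $f_i$ for $i\leq m$. Then, for $a=m+1,m+2,\dots$ in turn, subtract $\ell_a(o)$ from $\ell_a$, translate the variable of $\psi_a$ accordingly, and subtract from $\psi_a$ its Taylor polynomial of degree one. These changes preserve the linear span of $1,f_1,\dots,f_a$ for each $a$. Hence we may assume that $f=(f_1,\dots,f_{m+s})$ vanishes at $o$, that $\ell_a=\lambda_a(f)$ for a linear form $\lambda_a$ on $\R^{m+s}$, and that $\psi_a'(0)=0$.

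By assumption, $g=Q(df)$ for a constant quadratic form $Q$ on $\R^{m+s}$, which may be indefinite. At $o$ we have $df_a=0$ for $a>m$. Therefore $Q$ is positive definite on $\R^m\times\{0\}$. It follows that $Q(\xi)+K\sum_{a>m}\xi_a{}^2$ is positive definite for a large constant $K$. We fix such a $K$, and then choose $\varepsilon>0$ so small that
$$
\widetilde Q(\xi)=Q(\xi)+K\sum_{a>m}\xi_a{}^2-\varepsilon\sum_{a>m}\lambda_a(\xi)^2
$$
is still positive definite. Since $df_a=\psi_a'(\ell_a)\,d\ell_a$, we have
\begin{equation}\label{split}
g=\widetilde Q(df)+\sum_{a>m}\bigl(\varepsilon-K\psi_a'(\ell_a)^2\bigr)\,d\ell_a{}^2 .
\end{equation}

Write $\widetilde Q(\xi)=|\Lambda\xi|^2$ with a square matrix $\Lambda$, and put
$$
\chi_a(t)=\int_0^t\sqrt{\varepsilon-K\psi_a'(\tau)^2}\;d\tau .
$$
This function is analytic near $0$ because $\psi_a'(0)=0$. By (\ref{split}), the map
$$
F=\bigl(\Lambda f,\ \chi_{m+1}(\ell_{m+1}),\dots,\chi_{m+s}(\ell_{m+s})\bigr)
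$$
into $\R^{m+2s}$ induces $g$. It is an immersion, and hence an embedding near $o$.
\end{proof}

\begin{rem}
It is a classical device to absorb a term depending on one variable by a quadrature. It occurs in the construction of surfaces of revolution, and in the example at the end of \cite{AH2}. In the proof above it is applied once for each step of the chain.
\end{rem}

\subsection{Operations on chains}
We say that an object \textit{costs at most $s$} if it becomes available after at most $s$ steps are added to the given chain.

\begin{lem}\label{Lem_cost}
Let $u,v,\varphi$ be available.

$(1)$ If $B$ is a bilinear map of rank at most $r$, then $B(u,v)$ costs at most $2r$.

$(2)$ If $u,v,\varphi$ are real valued, then the tensor $\varphi\,du\,dv$ costs at most $6$.

$(3)$ If $u,v$ are $(n,n)$-matrices over $\K$, then $uv$ costs at most $C\,n^{2.38}$. If $u(o)=I$, the same is true of $u^{-1}$.
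\end{lem}

\begin{proof}
(1) A product of two available real functions costs at most $2$, since $4ab=(a+b)^2-(a-b)^2$.

(2) Only three products occur in the identity
$$
2\varphi\,du\,dv=d(\varphi u)\,dv+d(\varphi v)\,du-d\varphi\,d(uv).
$$

(3) We represent the matrices by real ones of size at most $4n$. The first assertion then follows from (1) and Theorem~\ref{CW}. For the second we use Strassen's recursion \cite{St}. After adding an identity block, we may assume that the size is a power of $2$. Divide $u$ into four blocks $u_{ij}$ of equal size. Then $u^{-1}$ is obtained by a bounded number of block multiplications from the inverses of $u_{11}$ and $u_{22}-u_{21}u_{11}^{-1}u_{12}$, and both of these matrices equal $I$ at $o$. The cost $c(n)$ of inversion therefore satisfies $c(1)\leq 1$ and $c(2n)\leq 2c(n)+C\,n^{2.38}$. This gives $c(n)\leq C\,n^{2.38}$.
\end{proof}

\section{Products of two $1$-forms}

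The purpose of this section is to prove the following proposition.

\begin{prop}\label{Prop_product}
Let $x_i,x_i',y_i,y_i'$ $(1\leq i\leq n)$ be available functions. Then the tensor
$$
\Bigl(\sum_{i=1}^n x_i'\,dx_i\Bigr)\Bigl(\sum_{i=1}^n y_i'\,dy_i\Bigr)
$$
costs at most $C\,n^{11/6}$.
\end{prop}

\subsection{Widths of a quadrilinear form}
Let $T(v_1,v_2,v_3,v_4)$ be a real quadrilinear form, and let $\{j,k,l\}=\{2,3,4\}$. We define the \textit{width} $w_j(T)$ as the least $r$ such that
\begin{equation}\label{width}
T=\sum_{p,q=1}^r c_{pq}\,\lambda_p(v_1)\mu_p(v_j)\,\lambda_q'(v_k)\mu_q'(v_l)
\end{equation}
with constants $c_{pq}$ and linear forms $\lambda_p,\mu_p,\lambda_q',\mu_q'$. The three widths $w_2,w_3,w_4$ correspond to the three ways of pairing the arguments. Each of them is subadditive in $T$. If
$$
T=\langle B(v_1,v_j),B'(v_k,v_l)\rangle
$$
for bilinear maps $B,B'$ of rank at most $r$, then $w_j(T)\leq r$.

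When $v_1,\dots,v_4$ are maps on $M$, we denote by $T_{1j}$ the symmetric $2$-tensor obtained from $T(v_1,v_2,v_3,v_4)$ by replacing $v_1$ and $v_j$ with their differentials. For example, $T_{13}=T(dv_1,v_2,dv_3,v_4)$.

\begin{lem}\label{Lem_width}
If $v_1,\dots,v_4$ are available, then each of the two tensors $T_{1j}$ and $T_{1k}+T_{1l}$ costs at most $8\,w_j(T)$.
\end{lem}

\begin{proof}
Take an expression (\ref{width}) with $r=w_j(T)$, and put
$$
a_p=\lambda_p(v_1),\qquad b_p=\mu_p(v_j),\qquad
\Phi_p=\sum_q c_{pq}\,\lambda_q'(v_k)\mu_q'(v_l).
$$
All the $\Phi_p$ are linear combinations of the same $r$ products, so that together they cost at most $2r$. We have
$$
T_{1j}=\sum_p\Phi_p\,da_p\,db_p,\qquad
T_{1k}+T_{1l}=\sum_p b_p\,da_p\,d\Phi_p .
$$
By Lemma~\ref{Lem_cost} (2), each of these sums needs at most $6r$ further steps.
\end{proof}

\subsection{An identity obtained by the symbolic method}
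Let $0\leq t<e\leq d$ be integers. For $x,x'\in V_e$ and $y,y'\in V_d$, we define
\begin{align*}
A_j(x,x',y,y')&=\sum_{|\alpha|=j}\frac1{\alpha!}\,
\bigl\langle(\partial^\alpha x)\,y,\ (\partial^\alpha x')\,y'\bigr\rangle,\\
B_i(x,x',y,y')&=\sum_{|\alpha|=i}\frac1{\alpha!}\,
\bigl\langle(\partial^\alpha x)(\partial)\,y',\ (\partial^\alpha x')(\partial)\,y\bigr\rangle .
\end{align*}
In $A_j$ the polynomial $\partial^\alpha x$ multiplies $y$. In $B_i$ it acts on $y'$ as a differential operator. Below, $\binom{a}{j}$ means $a(a-1)\cdots(a-j+1)/j!$ for every integer $a$.

\begin{lem}\label{Lem_identity}
The following identity holds:
$$
\langle x,x'\rangle\langle y,y'\rangle
=\sum_{j=0}^{t}\binom{t-e}{t-j}A_j-\sum_{i=0}^{e-t-1}\binom{i+t-e}{t}B_i .
$$
\end{lem}

\begin{proof}
Each $V_j$ is spanned by powers of linear forms. As usual in the symbolic method, it is therefore enough to check a multilinear identity for
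$$
x=\frac{(a\cdot z)^e}{e!},\quad x'=\frac{(a'\cdot z)^e}{e!},\quad
y=\frac{(b\cdot z)^d}{d!},\quad y'=\frac{(b'\cdot z)^d}{d!},
$$
where $a,a',b,b'$ are vectors of indeterminates. The formulas defining $A_j$ and $B_i$ make sense for polynomials of any degree. So we may substitute the formal series $\exp(a\cdot z),\dots,\exp(b'\cdot z)$, and afterwards take the part of degree $(e,e,d,d)$ in $(a,a',b,b')$.

We have $\langle\exp(a\cdot z),\exp(b\cdot z)\rangle=\exp(a\cdot b)$ and $u(\partial)\exp(b\cdot z)=u(b)\exp(b\cdot z)$. Hence the substitution turns $A_j$ and $B_i$ into
$$
\frac{(a\cdot a')^j}{j!}\exp(a\cdot a')\,E
\qquad\text{and}\qquad
\frac{(a\cdot a')^i}{i!}\,E,
$$
respectively, where $E=\exp(a\cdot b'+a'\cdot b+b\cdot b')$. Expanding $\exp(a\cdot a')$ and taking the part of degree $(e,e,d,d)$, we obtain
$$
A_j=\sum_{i=0}^e\binom ij B_i,\qquad
B_e=\frac{(a\cdot a')^e}{e!}\,\frac{(b\cdot b')^d}{d!}
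=\langle x,x'\rangle\langle y,y'\rangle .
$$
Vandermonde's convolution now gives
$$
\sum_{j=0}^t\binom{t-e}{t-j}A_j=\sum_{i=0}^e\binom{i+t-e}{t}B_i .
$$
The coefficient of $B_i$ on the right is $1$ for $i=e$, and is $0$ for $e-t\leq i<e$. This proves the lemma.
\end{proof}

\begin{rem}
For $e=1$ and $t=0$ the identity reads
$$
\langle x,x'\rangle\langle y,y'\rangle
=\langle xy,x'y'\rangle-\langle x(\partial)y',x'(\partial)y\rangle,
$$
which is the commutation relation between multiplication and differentiation. The point of the general identity is that it contains only those $A_j$ and $B_i$ whose indices are well below $e$. These forms have few summands.
\end{rem}

\subsection{Proof of Proposition~\ref{Prop_product}}
Let $t\geq1$ be the least integer with $n\leq\binom{15t}{5t}$. We use polynomials in $k=10t+1$ variables and put
$$
e=3t,\qquad d=5t,\qquad L=\lceil D_d/D_e\rceil .
$$
Then $D_j=\binom{10t+j}{j}$ and $L\leq 2D_d/D_e$. The ratios of consecutive terms of the sequence $\binom{15t}{5t}$ are bounded, so that $n\leq D_d\leq Cn$.

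By adding zero components and choosing orthonormal bases, we regard $y=(y_i)$ and $y'=(y_i')$ as maps into $V_d$. In the same way we regard $x=(x_i)$ and $x'=(x_i')$ as maps into the direct sum of $L$ copies of $V_e$, with components $x^{(I)},x'^{(I)}$ $(1\leq I\leq L)$. We order the arguments as $(v_1,v_2,v_3,v_4)=(x,x',y,y')$ and put
$$
U=\langle x,x'\rangle\langle y,y'\rangle .
$$
The tensor in the proposition is $U_{13}$.

Let $\widetilde A_j=\sum_I A_j(x^{(I)},x'^{(I)},y,y')$, and define $\widetilde B_i$ in the same way. By Lemma~\ref{Lem_identity} we have $U=T+T'$, where $T$ is a linear combination of the $\widetilde A_j$ with $j\leq t$, and $T'$ is a linear combination of the $\widetilde B_i$ with $i<2t$. We write
$$
U_{13}=T_{13}-T'_{14}+(T'_{13}+T'_{14}).
$$
By Lemma~\ref{Lem_width}, the cost of $U_{13}$ is at most
\begin{equation}\label{three}
8\,\{w_3(T)+w_4(T')+w_2(T')\}.
\end{equation}
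We estimate these three widths in turn.

(i) For $|\alpha|=j$, the map $(x^{(I)},y)\mapsto(\partial^\alpha x^{(I)})\,y$ has rank at most $D_{8t-j}$ by Lemma~\ref{Lem_poly}. There are $D_j$ such multi-indices, and hence $w_3(\widetilde A_j)\leq LD_jD_{8t-j}$. The ratio $D_{j+1}/D_j=(k+j)/(j+1)$ decreases with $j$, so that $D_jD_{8t-j}\leq D_tD_{7t}$ for $j\leq t$. Thus
$$
w_3(T)\leq (t+1)\,L\,D_tD_{7t}.
$$

(ii) For $|\alpha|=i$, the map $(x^{(I)},y')\mapsto(\partial^\alpha x^{(I)})(\partial)\,y'$ has rank at most $D_d$ by the same lemma. Hence $w_4(\widetilde B_i)\leq LD_iD_d$, and
$$
w_4(T')\leq 2t\,L\,D_{2t}D_{5t}.
$$

(iii) Expanding the differential operators in $B_i$ into monomials, we get
$$
\widetilde B_i=\sum_{|\beta|=|\gamma|=e-i}c_{\beta\gamma}(x,x')\,
\langle\partial^\beta y',\partial^\gamma y\rangle .
$$
Each $c_{\beta\gamma}$ is a sum over $I$ of bilinear forms in $(x^{(I)},x'^{(I)})$. So the bilinear map $(c_{\beta\gamma})_{\beta,\gamma}$ has rank at most $LD_e{}^2\leq 2D_eD_d$. On the other hand, (\ref{adj}) gives
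$$
\langle\partial^\beta y',\partial^\gamma y\rangle
=\bigl\langle z^\gamma,(\partial^\beta y')(\partial)\,y\bigr\rangle .
$$
For a fixed $\beta$, these are the components of a bilinear map of rank at most $D_d$. Taken for all $\beta$, they form a bilinear map of rank at most $D_eD_d$. Therefore $w_2(\widetilde B_i)\leq 2D_eD_d$, and
$$
w_2(T')\leq 4t\,D_{3t}D_{5t}.
$$

Since $L\leq 2D_{5t}/D_{3t}$, we conclude that (\ref{three}) is at most
\begin{equation}\label{total}
32\,t\,D_{5t}\left(\frac{D_tD_{7t}}{D_{3t}}+\frac{D_{2t}D_{5t}}{D_{3t}}+D_{3t}\right).
\end{equation}
For $b=1,2,3,5,7$, Stirling's formula gives
$$
C^{-1}t^{-1/2}\rho_b{}^t\leq D_{bt}\leq C\rho_b{}^t,\qquad
\rho_b=\frac{(10+b)^{10+b}}{10^{10}\,b^b},
$$
and we have
\begin{gather*}
\rho_1<29,\qquad \rho_2<223,\qquad 1121<\rho_3<1122,\\
14012<\rho_5<14013,\qquad \rho_7<100500 .
\end{gather*}
Hence the three numbers $\rho_1\rho_7/\rho_3$, $\rho_2\rho_5/\rho_3$ and $\rho_3$ are all less than $2790$, and (\ref{total}) is at most $C\,2800^tD_{5t}$. Since $2800<5^5$, we have $2800^6<14000^5$. Together with $14000^t\leq CD_{5t}$, this gives $2800^t\leq CD_{5t}{}^{5/6}$. The cost of $U_{13}$ is therefore at most $CD_{5t}{}^{11/6}\leq C\,n^{11/6}$.
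\hfill$\Box$

\section{Proof of the main theorem}

We treat the two lists of Theorem~\ref{Class} separately, and then combine the results. The invariant metric of an irreducible symmetric space is unique up to a constant factor, and such a factor does not affect embeddability.

\subsection{The spaces of the first list}

\begin{prop}\label{Prop_I}
An $m$-dimensional space of the list $({\rm I})$, compact or non-compact, admits a local analytic isometric embedding in dimension at most $C\,m^{1.19}$.
\end{prop}

\begin{proof}
Take the standard realization of the Lie algebra as a real subalgebra of $\mathfrak{gl}(l,\C)$ which is stable under conjugate transposition. Here $l=n$ or $2n$, and $l^2\leq Cm$ in each case. The subspace $\mathfrak p$ of the Cartan decomposition consists of the Hermitian elements of the algebra. In the case of $\mathfrak{sl}(n,\K)$ we enlarge $\mathfrak p$ to $\mathfrak p+\R I$. This replaces $M$ locally by $M\times\R$, and it is enough to embed the latter space.

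Now $\mathfrak p$ is the space of all Hermitian matrices satisfying at most two equations of the forms $\overline X=JXJ^{-1}$ and ${}^tX=-JXJ^{-1}$, with constant matrices $J$. In particular, it contains the odd powers of each of its elements.

Put $\epsilon=1$ in the non-compact case and $\epsilon=\sqrt{-1}$ in the compact case. Near the identity, $\exp(\epsilon\mathfrak p)$ is a totally geodesic submanifold of the space of positive Hermitian matrices or of $U(l)$, respectively. With the metric
$$
g=\epsilon^2\tr(P^{-1}dP\,P^{-1}dP)=-\epsilon^2\Retr\bigl(dP\,d(P^{-1})\bigr),
$$
it is a local model of our space (\cite{He}, Chapters IV and V). For small $X\in\mathfrak p$, put
$$
P=(I+\epsilon X)(I-\epsilon X)^{-1}
=\exp\Bigl(2\epsilon\sum_{j\geq0}\frac{\epsilon^{2j}X^{2j+1}}{2j+1}\Bigr).
$$
The series defines a local diffeomorphism of $\mathfrak p$ at $0$. Hence linear coordinates of $X$ are analytic coordinates on $\exp(\epsilon\mathfrak p)$.

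By Lemma~\ref{Lem_cost} (3), the matrices $P$ and $P^{-1}$ cost at most $C\,l^{2.38}\leq C\,m^{1.19}$. Once they are available, so is $g$. The assertion follows from Proposition~\ref{Prop_chain}.
\end{proof}

\subsection{Grassmann manifolds and their duals}

\begin{prop}\label{Prop_II}
Let $1\leq p\leq q$. The Grassmann manifold of $p$-planes in $\K^{p+q}$ and its non-compact dual admit local analytic isometric embeddings in dimension at most
$$
C\min\{\,p^{0.38}q^2,\ p^2q^{11/6}\,\}.
$$
\end{prop}

\begin{proof}
Put $\delta=1$ in the compact case and $\delta=-1$ in the non-compact case, and let $J=\operatorname{diag}(I_p,\delta I_q)$. Our space consists of the $p$-planes on which the Hermitian form $J$ is positive definite. For a small $(q,p)$-matrix $Z$ over $\K$, put
$$
Y=\begin{pmatrix} I-\delta Z^*Z\\ 2Z\end{pmatrix}(I+\delta Z^*Z)^{-1},
\qquad \Pi=YY^*J .
$$
Then $Y^*JY=I$, and $\Pi$ is the $J$-orthogonal projection onto the plane spanned by the columns of $Y$. The real components of $Z$ are analytic coordinates. The tensor
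\begin{equation}\label{Gr1}
g=\frac\delta2\Retr(d\Pi\,d\Pi)
\end{equation}
is invariant under the unitary group of $J$, and equals $4\Retr(dZ^*dZ)$ at $Z=0$. Hence it is the symmetric metric.

The matrix $\theta=Y^*J\,dY$ is skew-Hermitian. Substituting $d\Pi=dY\,Y^*J+Y\,dY^*J$ into (\ref{Gr1}), we obtain a second expression
\begin{equation}\label{Gr2}
g=\delta\Retr(dY^*J\,dY)-\delta\sum_{a,b=1}^p|\theta_{ab}|^2 .
\end{equation}

Divide $Z$ into at most $2q/p$ square blocks of size $p$, adding zero rows if necessary. By Lemma~\ref{Lem_cost} (3), the matrix $Y$ costs at most $C\,p^{1.38}q$. Up to the constant, this number and the dimension of the space are at most each of the two bounds in the proposition. Once $Y$ is available, we can continue in two ways.

First, $\Pi$ is obtained by at most $C(q/p)^2$ block multiplications. Thus, by (\ref{Gr1}), the metric $g$ costs at most $C\,p^{0.38}q^2$.

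Second, the first term of (\ref{Gr2}) is already available. The remaining term is, up to sign, a sum of the squares of at most $4p^2$ real $1$-forms. Each of these has the form $\sum x_i'\,dx_i$, with at most $4(p+q)\leq 8q$ terms and with available $x_i,x_i'$. By Proposition~\ref{Prop_product}, the metric $g$ costs at most $C\,p^2q^{11/6}$.

We apply Proposition~\ref{Prop_chain} to the shorter of the two chains.
\end{proof}

\subsection{Completion of the proof}
The minimum of two positive numbers is at most any weighted geometric mean of them. Therefore
\begin{align*}
\min\{p^{0.38}q^2,\ p^2q^{11/6}\}
&\leq(p^{0.38}q^2)^{1/10}(p^2q^{11/6})^{9/10}\\
&=p^{1.838}q^{1.85}\leq(pq)^{1.85}.
\end{align*}
So an irreducible factor of dimension $m_i$ is embedded in dimension $C\,m_i{}^{1.85}$ if it belongs to the list (II), and in dimension $C\,m_i{}^{1.19}$ if it belongs to the list (I). By Theorem~\ref{JC}, the finitely many exceptional spaces satisfy the latter bound after $C$ is enlarged. A Euclidean factor satisfies it trivially.

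We take the product of the embeddings of the factors. Since $\sum m_i{}^\gamma\leq(\sum m_i)^\gamma$ for $\gamma\geq1$, this proves the general bound of Theorem~\ref{MainTh} and the assertion (2). With finitely many exceptions, a space of rank one belongs to the list (II) with $p=1$. Hence (1) and Corollary~\ref{MainCor} follow from Proposition~\ref{Prop_II}.
\hfill$\Box$

\begin{rem}
For the compact spaces of the list (I), the matrix $P$ is itself an isometric embedding in dimension $O(m)$. The content of Proposition~\ref{Prop_I} lies in the non-compact case. Its proof shows that $1.19$ can be replaced by any number greater than $\omega/2$, where $\omega$ is the exponent of matrix multiplication. The constant then depends on that number.
\end{rem}

\section{Applications}

\subsection{Lie groups with left-invariant metrics}
Propositions~\ref{Prop_chain} and \ref{Prop_product} do not require the space to be symmetric. We apply them to two classes of Lie groups. In dimension three, the second class consists of all the solvable groups considered in \cite{AH1} and \cite{AH2}.

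\begin{thm}\label{Appl1}
Let $G$ be an $m$-dimensional Lie group with any left-invariant Riemannian metric, and let $\mathfrak g$ be its Lie algebra.

$(1)$ If $\mathfrak g$ is $2$-step nilpotent and $q=\dim[\mathfrak g,\mathfrak g]\geq1$, then $\nu(G)\leq C\,q\,m^{11/6}$. In particular, $\nu(G)\leq C\,m^{11/6}$ for the Heisenberg groups.

$(2)$ If $\mathfrak g$ has an abelian ideal of codimension one, then $\nu(G)\leq15m$.
\end{thm}

\begin{proof}
(1) Choose orthonormal bases of $[\mathfrak g,\mathfrak g]$ and of its orthogonal complement. In the corresponding exponential coordinates $z_a$, $x_i$, the metric is
$$
\sum_i dx_i{}^2+\sum_{a=1}^q\Bigl(dz_a-\frac12\sum_j\Bigl(\sum_i c_{ij}^a x_i\Bigr)dx_j\Bigr)^2,
$$
where $c_{ij}^a$ are the structure constants. Each of the $q$ forms in the second sum has at most $m$ terms, and its coefficients are available without any step. We apply Propositions~\ref{Prop_product} and \ref{Prop_chain}.

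(2) Let $\mathfrak a$ be the ideal, let $e_0$ be a unit vector orthogonal to it, and put $A=\operatorname{ad}e_0|_{\mathfrak a}$. In the coordinates $(t,y)\mapsto\exp(te_0)\exp y$, where $y\in\mathfrak a$, the metric is
$$
dt^2+|dy+Ay\,dt|^2=dt^2+|dy|^2+2\sum_{i=1}^{m-1}(Ay)_i\,dy_i\,dt+|Ay|^2dt^2 .
$$
The function $|Ay|^2$ costs at most $m-1$. By Lemma~\ref{Lem_cost} (2), the last $m$ terms then cost at most $6m$ in total. Hence Proposition~\ref{Prop_chain} applies with $s\leq7m$.
\end{proof}

\subsection{Hurwitz's problem}
Let $\sigma(n)$ be the least $s$ for which there is an identity
$$
(x_1{}^2+\cdots+x_n{}^2)(y_1{}^2+\cdots+y_n{}^2)=b_1(x,y)^2+\cdots+b_s(x,y)^2,
$$
where the $b_i$ are bilinear forms with complex coefficients. The problem of finding $\sigma(n)$ goes back to Hurwitz. Hrube\v{s} \cite{Hr} proved that $\sigma(n)=O(n^{1.62})$, and to our knowledge no superlinear lower bound is known. The Gauss equation ties this number to our problem.

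\begin{thm}\label{Appl2}
Let $M$ be the complex projective or complex hyperbolic space of complex dimension $n\geq2$. Then
$$
2n+\frac14\,\sigma(n-1)\ \leq\ \nu(M)\ \leq\ C\,n^{11/6}.
$$
\end{thm}

\begin{proof}
The upper bound is Theorem~\ref{MainTh} (1). Suppose that an open subset of $M$ is isometrically embedded in codimension $r$, and let $\alpha$ be the second fundamental form at one point. Let $J$ be the complex structure, and take two mutually orthogonal complex subspaces $E_1,E_2$ of the tangent space, each of real dimension $2\lfloor n/2\rfloor\geq n-1$.

Since the holomorphic sectional curvature is a non-zero constant, there is a constant $c\neq0$ such that $R(X,JX,Y,JY)=c\,|X|^2|Y|^2$ for $X\in E_1$ and $Y\in E_2$. The Gauss equation gives
$$
c\,|X|^2|Y|^2=\langle\alpha(X,Y),\alpha(JX,JY)\rangle
-\langle\alpha(X,JY),\alpha(JX,Y)\rangle .
$$
The right hand side is a sum of $2r$ products of two bilinear forms on $E_1\times E_2$. Over $\C$, each such product divided by $c$ is a sum of two squares of bilinear forms. Hence $\sigma(n-1)\leq4r$.
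\end{proof}

\begin{rem}
If the lower bound for $P^n(\C)$ in (\ref{gap}) has the right order, then $\sigma(n)=O(n)$. If instead $\sigma(n)\geq n^{1+\varepsilon}$ for some $\varepsilon>0$ and all large $n$, then by Theorem~\ref{Appl2} the growth of $\nu(P^n(\C))$ lies strictly between linear and quadratic. Such a bound on $\sigma(n)$ would also imply an exponential lower bound for non-commutative circuits computing the permanent \cite{HWY}. We do not know whether $\nu(P^n(\C))/n$ is unbounded, nor whether the whole of $P^n(\C)$ has a smooth isometric embedding in subquadratic dimension.
\end{rem}

\end{document}
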